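# The adaptivity gap of stochastic knapsack is between 2 and 9/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic knapsack, items have known values and independent random sizes. The adaptivity gap is the worst-case ratio between the best adaptive policy and the best fixed insertion order. It was known to lie in [1+1/e, 4], with the upper bound dating from 2008. We show that it lies in [2, 9/4], and that it is exactly 2 in the limit of small items. We also give a polynomial-time non-adaptive (9/4+ε)-approximation. The upper bound adapts the bid-price argument and the high-to-low ordering that Ma, Simchi-Levi and Zhao used for static price calendars.

## 1. Introduction

There are $n$ items and a knapsack of capacity 1. Item $i$ has a known value $v_i\ge0$ and a random size $s_i\ge0$. The sizes are independent and their distributions are known. A policy inserts items one at a time and earns the value of each item that fits. The first item that does not fit earns nothing and ends the process.

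Let $\mathrm{ADAPT}$ be the optimal expected value of a policy that sees each size after insertion. Let $\mathrm{NA}$ be the optimal expected value of an order fixed in advance. The *adaptivity gap* is the supremum of $\mathrm{ADAPT}/\mathrm{NA}$ over all instances. An item is *ε-small* if $\mathbb E\min(s_i,1)\le\varepsilon$.

### Previous results

Dean, Goemans and Vondrák [1] introduced the notion of an adaptivity gap for this problem. They proved that the gap lies in $[5/4,4]$, with a polynomial-time non-adaptive 4-approximation. For ε-small items they proved an upper bound of $2+O(\varepsilon)$.

In 2026, Barak and Talgam-Cohen [2] raised the lower bound to $1+1/e\approx1.37$. The general upper bound remained 4. They also studied the *risky* variant, in which an overflow forfeits all value and a non-adaptive policy is a fixed set. There they proved that the gap lies in $[2,8.47]$.

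The $(2+\varepsilon)$-approximations of Bhalgat [3] and Ma [4] are adaptive, so they do not bound the gap.

### New results

**Theorem 1.** Every instance satisfies $\mathrm{ADAPT}\le\frac94\,\mathrm{NA}$. For fixed $\varepsilon>0$ and explicitly given finite size distributions, an order of expected value at least $\mathrm{ADAPT}/(\frac94+\varepsilon)$ can be computed in polynomial time.

**Theorem 2.** For every $\varepsilon>0$ there is an instance with unit values, two-point size distributions and only ε-small items for which $\mathrm{ADAPT}\ge(2-\varepsilon)\,\mathrm{NA}$. In the risky variant, the same instance has gap at least $3-\varepsilon$.

| Adaptivity gap | Previously | This paper |
|---|---|---|
| General items | $[1.37,\ 4]$ | $[2,\ 2.25]$ |
| ε-small items, $\varepsilon\to0$ | at most 2 | exactly 2 |
| Risky variant | $[2,\ 8.47]$ | at least 3 |

This settles the small-item case. For general items we do not determine the exact constant, and a factor of 9/8 remains. We conjecture that the answer is 2.

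### The idea and its sources

Ma, Simchi-Levi and Zhao [5] compare a static price calendar with dynamic pricing. They put a bid price on inventory, discard offers that do not cover it, and split earnings into a payment for inventory and a surplus. If inventory runs out, the payment is large. If it does not, the whole surplus is collected. This argument descends from prophet inequalities [6, 7]. They also show that, under stationary demand, a calendar should run from high prices to low ones.

We use both ideas, with knapsack capacity as the inventory. The obstacle is that an overflowing item earns nothing, whereas partly served demand in [5] earns a proportional amount. Larger items waste more capacity, so they must pay a higher price.

We therefore follow a run of the adaptive policy and raise the bid price when it uses a large, valuable item. If the policy is good, some run accumulates a large surplus. We reorder the items of that run, putting the large ones first, from high price to low. The item that last raised the price goes at the very front, where it meets an empty knapsack, and its value pays for the price increase.

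Affine upper bounds on the adaptive value function also appear in [8]. Our lower bound uses a size gadget from Barak et al. [9], who study a knapsack problem with insertion costs.

## 2. Proof of Theorem 2

Fix an integer $k\ge2$. Put $\alpha=1/k$ and $\delta_i=\alpha2^{i-1-N}$ for $i=1,\dots,N$. There are $2N$ items of value 1. Each is *big* with probability $\alpha$ and *little* otherwise.

- Item $A_i$ has little size $\delta_i$ and big size $1-\sum_{l<i}\delta_l$.
- Item $B_i$ has little size 0 and big size 2.

All items are $2\alpha$-small.

**Non-adaptive policies.** If $j>i$, both sizes of $A_j$ are at least $\delta_j>\sum_{l<i}\delta_l$. So a big $A_i$ never fits together with $A_j$. A fixed set therefore fits only if all its members are little, except possibly its highest-indexed $A$-item. Hence every fixed set of $t$ items fits with probability at most $(1-\alpha)^{t-1}$. Applying this to the prefixes of an order gives
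$$\mathrm{NA}\le\sum_{t\ge1}(1-\alpha)^{t-1}=k.$$
In the risky variant, the non-adaptive value is at most $\max_t t(1-\alpha)^{t-1}=k(1-\alpha)^{k-1}$.

**Adaptive policies.** Insert $A_1,A_2,\dots$ until one is big. That item fills the knapsack exactly. Then insert $B$-items until overflow. As $N\to\infty$, the expected value tends to $k+(k-1)$. The limiting ratio is at least $2-1/k$.

In the risky variant, if $A_t$ is the first big item, insert $(k-t)^+$ of the $B$-items and stop. The expected value tends to
$$\sum_{t=1}^k\alpha(1-\alpha)^{t-1}\,k(1-\alpha)^{k-t}+2k(1-\alpha)^k=(3-2\alpha)\,k(1-\alpha)^{k-1}.$$
The limiting ratio is at least $3-2/k$. Taking $k$ and then $N$ large proves the theorem. ∎

## 3. Bid-price accounting

An *offer* is a pair $(i,r)$ with $r\in[0,1]$ and $\Pr[s_i\le r]>0$. For an offer, write
$$p=\Pr[s_i\le r],\qquad q=1-p,\qquad \mu=\mathbb E[s_i\mid s_i\le r],\qquad w=v_ip.$$
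Note that $\mu\le r$. A *priced offer* also has a price $a\ge0$, a credit $d\ge0$ and a fallback $z$ satisfying
$$w\ge p(a\mu+d)+qz,\qquad z\ge ar.\tag{1}$$
Thus its expected value covers a payment of $as_i+d$ when $s_i\le r$, and a payment of $z$ otherwise.

Consider a sequence of priced offers on distinct items, renumbered $1,\dots,m$. Let $V(R)$ be the expected value of inserting these items in order into a knapsack of capacity $R\in[0,1]$. Put
$$S_k=\sum_{j\le k}s_j,\qquad Y_k=\sum_{j\le k}(a_js_j+d_j).$$
Let $K$ be the first $k$ with $s_k>\min(r_k,R-S_{k-1})$, and let $K=\infty$ if there is none. Define
$$Z=\begin{cases}
Y_m & \text{if }K=\infty\quad(\textit{completion}),\\
Y_{K-1}+z_K & \text{if }S_{K-1}+r_K\le R\quad(\textit{fallback}),\\
Y_{K-1}+a_K(R-S_{K-1}-\mu_K) & \text{otherwise}\quad(\textit{stock-out}).
\end{cases}$$

**Lemma 3.** $V(R)\ge\mathbb E Z$.

*Proof.* All items before $K$ fit, so $V(R)\ge\mathbb E\sum_{k<K}v_k$. Condition on $K\ge k$ and on $s_1,\dots,s_{k-1}$. Put $x=R-S_{k-1}\ge0$ and drop the index $k$. It suffices to show that this step contributes at least as much in expectation to $\sum_{k<K}v_k$ as to $Z$.

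If $x\ge r$, this is (1).

Suppose $x<r$, and let $P=\Pr[s\le x]$. Then
$$0\le\mathbb E[s\mathbf 1_{s\le x}]\le p\mu-(p-P)x.\tag{2}$$
So $xP/p\ge x-\mu$. Since $z\ge ax$, we get $zP/p\ge a(x-\mu)$. Multiplying (1) by $P/p$ now gives
$$vP\ge P(a\mu+d)+qa(x-\mu).$$
Inequality (2) also gives
$$\mathbb E[(as+d)\mathbf 1_{s\le x}]\le P(a\mu+d)-(p-P)a(x-\mu).$$
Therefore $vP\ge\mathbb E[(as+d)\mathbf 1_{s\le x}]+(1-P)a(x-\mu)$, as required. ∎

One random variable describes stock-out for all $R$ at once. Let $J$ be the first index with $s_J>r_J$, and set $L=S_{J-1}+r_J$. If there is no such index, set $L=S_m$. Then
$$\text{stock-out occurs if and only if }L>R.\tag{3}$$
Indeed, on completion $L=S_m\le R$. On fallback $J=K$ and $L=S_{K-1}+r_K\le R$. On stock-out, both $S_{K-1}+r_K$ and $S_K$ exceed $R$, and $L$ is at least one of them.

## 4. Lists and their value

### Parameters

For $\theta\in[0,4/9]$, define
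$$\xi=\frac{\theta}{4-8\theta},\qquad \lambda=\frac54+\xi,\qquad \tau=1-\xi,\qquad c=(1-\theta)\xi,$$
$$\kappa=\frac{\tau\theta}{1-2\theta},\qquad h=\tau+\kappa\theta=\frac{(1-\theta)^2\tau}{1-2\theta}.$$
Here $\lambda$ is the bid price for items of mean size $\theta$, and $\tau$ is the surplus to be collected. Always $\lambda+\tau=9/4$. We write $\lambda_\mu$ for the value of $\lambda$ at $\theta=\mu$.

As $\theta$ increases, $\xi$ increases from 0 to 1. The quantity $c=\frac\theta4\cdot\frac{1-\theta}{1-2\theta}$ also increases.

**Lemma 4.** For $\theta\in[0,4/9]$:

- (a) $\theta\lambda+(1-\theta)\tau=1$.
- (b) $(1-\theta)\lambda\ge1$, $h\le1$ and $\kappa\le1$.
- (c) $c\le\frac54\theta$ and $c+h\le\frac54$.

*Proof.* Part (a) follows from $(1-2\theta)\xi=\theta/4$. Part (b) follows from the identities
$$(1-\theta)\lambda-1=\frac{(1-3\theta)^2}{4(1-2\theta)},\quad 1-h=\frac{\theta(1-3\theta)^2}{4(1-2\theta)^2},\quad 1-\kappa=\frac{(2-5\theta)^2}{4(1-2\theta)^2}.$$
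The first claim in (c) follows from $1-\theta\le5-10\theta$. For the second, if $\theta\le7/20$ then $c<1/4$ and $h\le1$. If $\theta\ge7/20$, then
$$4(1-2\theta)^2\left(\tfrac54-c-h\right)=1-4\theta+\theta^2+7\theta^3=\left(\theta-\tfrac25\right)^2\left(7\theta+\tfrac{33}5\right)+\tfrac4{25}\left(\theta-\tfrac7{20}\right)\ge0.\qquad∎$$

### Lists

Fix $\theta$. Consider an offer with credit $d\ge0$.

- It is a **front offer** if $\mu\le\theta$ and (1) holds with
$$a=\lambda_\mu,\qquad z=\max\{\lambda_\mu r,\ 1-(\theta-r)^+\xi\}.$$
- It is a **back offer at balance $F$** if $\frac54\mu\le F+c$ and (1) holds with
$$a=\tfrac54,\qquad z=\tfrac54r+(\tau-F)^+.$$

Both properties are preserved when $\theta$ or $F$ increases, or when $d$ decreases. We call this *monotonicity*.

A **$\theta$-list with initial balance $F_0\ge0$** is a possibly empty sequence of offers on distinct items, with credits $d_1,\dots,d_m$. Writing $F_k=F_0+d_1+\dots+d_k$, we require:

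1. The sequence consists of front offers in nonincreasing order of $\mu$, followed by back offers.
2. A back offer in position $k$ is a back offer at balance $F_{k-1}$.
3. $F_m\ge\tau$.

Prices along a list run from high to low, and all are at least $5/4$.

**Lemma 5.** Take a $\theta$-list with initial balance $F_0$. Take any offer, called the *opener*, on an item outside the list, with parameters $w,p,\mu$. Inserting the opener and then the list has expected value at least
$$w+p\bigl(1-\lambda\max(\mu,\theta)-F_0\bigr).\tag{4}$$

*Proof.* Let $V$, $Z$ and $L$ refer to the list. Put $g(R)=h\cdot\frac{R-\theta}{1-\theta}$ and $\ell=\min(L,\theta)$.

**Step 1: capacities $R\in[\theta,1]$.** We show that
$$F_0+V(R)\ge\mathbb E\bigl[(\tau+\kappa\ell)\mathbf 1_{L\le R}+g(R)\mathbf 1_{L>R}\bigr].\tag{5}$$
By Lemma 3 and (3), it suffices to bound $F_0+Z$ in each case. We use $\kappa\le1$ throughout.

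*Completion.* Here $F_0+Z\ge F_m+\frac54S_m\ge\tau+\kappa\ell$.

*Fallback at a back offer.* Here
$$F_0+Z\ge F_{K-1}+\tfrac54(S_{K-1}+r_K)+(\tau-F_{K-1})^+\ge\tau+\kappa\ell.$$

*Fallback at a front offer.* We have
$$1-(\theta-r)^+\xi\ge\tau+\kappa\min(r,\theta).$$
Indeed, both sides are affine on $[0,\theta]$ and constant afterwards. The inequality holds at $r=0$ because $\theta\le1$, and at $r=\theta$ because $h\le1$. Hence
$$Z\ge\tfrac54S_{K-1}+\tau+\kappa\min(r_K,\theta)\ge\tau+\kappa\ell.$$

*Stock-out at a front offer.* All earlier prices are at least $a_K=\lambda_{\mu_K}$, and $\mu_K\le\theta\le R\le1$. By Lemma 4(b),
$$Z\ge a_K(R-\mu_K)\ge\frac{R-\mu_K}{1-\mu_K}\ge\frac{R-\theta}{1-\theta}\ge g(R).$$

*Stock-out at a back offer.* Here
$$F_0+Z\ge F_{K-1}+\tfrac54(R-\mu_K)\ge\tfrac54R-c\ge g(R).$$
The last inequality compares two affine functions. It holds at $R=\theta$ and at $R=1$ by Lemma 4(c).

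**Step 2: capacities $R\in[0,\theta)$.** Condition (1) remains true if all prices are set to 0 while the credits and fallbacks are kept. Then $F_0+Z\ge\tau$ on completion or fallback, and $Z\ge0$ on stock-out. So
$$F_0+V(R)\ge\tau\Pr[L\le R].\tag{6}$$

**Step 3: an affine lower bound.** For each realization of $L$, define
$$G(R)=(1-\theta)\tau\cdot\frac{R-\ell}{1-\theta-\ell}.$$
By Lemma 4, $G(1-\theta)=(1-\theta)\tau=1-\lambda\theta$, and the slope of $G$ lies between 0 and $h/(1-\theta)\le\lambda$. We compare $G$ with the integrands of (5) and (6).

- If $R<\theta$ and $L>R$, then $R<\ell$, so $G(R)\le0$.
- If $R<\theta$ and $L\le R$, then $G(R)\le G(1-\theta)\le\tau$.
- If $R\ge\theta$ and $L>R$, then $\ell=\theta$, so $G(R)=g(R)$.
- If $R\ge\theta$ and $L\le R$, then $G(R)\le G(1)=\tau+\frac{\tau\theta\ell}{1-\theta-\ell}\le\tau+\kappa\ell$.

Hence $F_0+V(R)\ge\bar G(R):=\mathbb E\,G(R)$ for all $R\in[0,1]$. The function $\bar G$ is affine, and
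$$\bar G(1-\mu)\ge1-\lambda\theta-\lambda\cdot(\mu-\theta)^+=1-\lambda\max(\mu,\theta).$$

The opener's size $s$ is independent of the sizes in the list. So the whole order earns at least
$$w+\mathbb E[V(1-s)\mathbf 1_{s\le r}]\ge w+p\bigl(\bar G(1-\mu)-F_0\bigr),$$
which is at least (4). ∎

## 5. Extracting a list from an adaptive policy

Add a dummy item of value 0 and size 0, to be used only as an opener.

**Lemma 6.** If $\mathrm{ADAPT}>9/4$, then for some $\theta$ there are a $\theta$-list and an opener for which (4) is at least 1.

*Proof.* Fix a policy with expected value greater than $9/4$.

**The observer.** An observer watches the policy and maintains a pair $(\theta,F)$, initially $(0,0)$. Suppose the policy is about to insert item $i$ with remaining capacity $r$. If $\Pr[s_i\le r]=0$, the observer does nothing. Otherwise, for the offer $(i,r)$, consider the surplus
$$D=w-\lambda\cdot(p\mu+qr)-q\,(\tau-F)$$
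as a continuous function of $\theta$. The observer raises $\theta$ by the least amount, possibly zero, that makes one of the following true:

$$\text{(i) }\tau\le F,\qquad\text{(ii) }D\le0,\qquad\text{(iii) }\tfrac54\mu\le F+c,\qquad\text{(iv) }\mu\le\theta.$$

This is well defined, since the conditions are closed and (i) holds at $\theta=4/9$. At the new $\theta$, the observer gives the offer credit $d=D^+/p$ and adds $d$ to $F$. If now $F\ge\tau$, the observer halts.

**The observer halts on some run.** Suppose not. Let
$$\Phi=\lambda r+\tau-F,$$
where $r$ is the remaining capacity, and let $\Phi=0$ after an overflow. Then $\Phi\ge0$ always, and initially $\Phi=9/4$. Raising $\theta$ does not increase $\Phi$, because $r\le1$. After the raise, the expected reward of the step plus the expected next potential equals
$$w+p\bigl(\lambda r-\lambda\mu+\tau-F-d\bigr)=\Phi+D-D^+\le\Phi.$$
A step with $p=0$ earns nothing and sets $\Phi$ to 0. Summing over steps shows that the policy earns at most $9/4$, a contradiction.

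Fix a run on which the observer halts, and let $\theta^*$ be the final value of $\theta$. When discussing a step of this run, we let $F$ be the balance before the step, and we evaluate all parameters after the raise.

Every step has $F\le\tau$, by minimality of the raise. If a step strictly raises $\theta$ or has $d>0$, then $D\ge0$. For such a step $D=pd$, that is,
$$w=p(\lambda\mu+d)+q\hat z,\qquad\text{where }\hat z=\lambda r+\tau-F.\tag{7}$$

**The opener.** If $\theta$ was never raised, use the dummy and set $F_0=0$. Then (4) equals 1.

Otherwise, use the last offer that strictly raised $\theta$, and let $F_0$ be its credit. Minimality of the raise and continuity give $\mu\ge\theta^*$ and $F\le\frac54\mu-c$. Since $r\ge\mu$,
$$\hat z\ge\lambda\mu+\tau-\tfrac54\mu+c=1+(\mu-\theta^*)\xi\ge1.$$
By (7), expression (4) equals $p+q\hat z\ge1$.

**The list.** Take all other offers of the run with $d>0$. For such an offer (ii) fails. Condition (i) also fails: otherwise the step would strictly raise $\theta$ and halt the observer, so it would be the opener. Two cases remain.

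- If (iii) holds, then (7) and $\lambda\ge5/4$ show that it is a back offer at balance $F$.
- If (iii) fails, then (iv) holds and $F<\frac54r-c$. So $\lambda\ge\lambda_\mu$ and $\hat z\ge\lambda r\ge\lambda_\mu r$. Moreover,
$$\hat z\ge\lambda r+\tau-\tfrac54r+c=1-(\theta-r)\xi\ge1-(\theta-r)^+\xi.$$
By (7), it is a front offer.

By monotonicity, these statements also hold at $\theta^*$.

Put the front offers first, in nonincreasing order of $\mu$. Follow them with the back offers in their original order. The balance before a back offer then includes every credit issued before that offer in the run, so by monotonicity it is still a back offer. The final balance is the observer's final $F$, which is at least $\tau$. The items are distinct because they come from one run. This is the required $\theta^*$-list. ∎

**Proof of the inequality in Theorem 1.** Let $0<T<\frac49\mathrm{ADAPT}$, and divide all values by $T$. Lemmas 6 and 5 give an order of scaled value at least 1. Hence $\mathrm{NA}\ge T$. Let $T$ increase to $\frac49\mathrm{ADAPT}$. ∎

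## 6. Small items

A single constant price gives a short proof of the small-item bound of [1], together with an additive bound. Put $w_{\max}=\max_iv_i\Pr[s_i\le1]$.

**Proposition 7.** Every instance satisfies $\mathrm{ADAPT}\le2\,\mathrm{NA}+w_{\max}$. If all items are ε-small with $\varepsilon<1$, then $\mathrm{ADAPT}\le\bigl(1+\frac1{1-\varepsilon}\bigr)\mathrm{NA}$.

*Proof.* Let $\lambda\ge0$ be a constant, and suppose that $\mathrm{ADAPT}>\lambda+1$. Run the observer with this $\lambda$, with $\tau=1$, and with no raises. The same potential argument shows that it halts on some run.

By (7), the offers of that run with $d>0$ are priced offers with $a=\lambda$ and $z=\lambda r+1-F$. Their total credit is at least 1. Keep them in their original order and apply Lemma 3 with $R=1$. On completion or fallback, $Z\ge1$. On stock-out, $Z\ge\lambda-\lambda\mu_K$.

Condition (1) gives $\lambda\mu_K\le w_{\max}$. So $\mathrm{NA}\ge1$ if $\lambda=1+w_{\max}$. For ε-small items, $\mu_K\le\varepsilon$, so $\mathrm{NA}\ge1$ if $\lambda=1/(1-\varepsilon)$. Rescaling the values gives both claims. ∎

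Together with Theorem 2, this shows that the gap for ε-small items lies in $[2,\ 2+\frac{\varepsilon}{1-\varepsilon}]$.

## 7. The algorithm

We prove the second part of Theorem 1 by searching for an opener and a list that nearly maximize (4). Assume $w_{\max}>0$. Fix a large integer $M$ and put $\eta=1/M$.

Lowering $r$ to the largest support point of $s_i$ that is at most $r$ leaves $p,\mu,w$ unchanged. It also preserves the front and back properties. So only polynomially many offers need to be considered.

**Guessing.** We have $w_{\max}\le\mathrm{ADAPT}\le nw_{\max}$. Among $O(M\log(n+1))$ geometrically spaced values of $T$, one satisfies
$$\mathrm{ADAPT}/(1+\eta)\le\tfrac94T<\mathrm{ADAPT}.$$
Divide all values by this $T$, and take the opener and list from Lemma 6. Truncate the list as soon as its balance reaches $\tau$. We may then assume that $F_0$ and all credits are at most 1.

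Round $\theta$ up to a multiple of $\eta$, capped at $4/9$. The list remains valid by monotonicity. Since $d\lambda/d\theta\le81/4$ and $\lambda\le9/4$, expression (4) drops by at most $23\eta$.

Next choose a multiple $F_0'$ of $\eta$ in $[F_0+2\eta,F_0+3\eta]$. With $F_0'$ in place of $F_0$, expression (4) is at least $1-26\eta$.

The algorithm tries all choices of $T$, $\theta$, $F_0'$ and the opener.

**Finding a list.** Consider an item $i$ other than the opener and a *level* $j\in\{0,\dots,M\}$. Let $d_{ij}$ be the largest multiple of $\eta/n$ in $[0,1]$ such that some offer on $i$ with this credit is a front offer, or a back offer at balance $j\eta$. If there is none, item $i$ may not use level $j$.

We seek an assignment of some of the items to levels, with item $i$ receiving credit $d_{ij}$ at level $j$, such that:

1. For each occupied level $j$, $F_0'$ plus the total credit on lower levels is at least $j\eta$.
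2. $F_0'$ plus the total credit is at least $\tau$.

Any such assignment gives a $\theta$-list with initial balance $F_0'$. Put the front offers first, sorted by $\mu$, and then the back offers in increasing order of level.

For the correct guess, such an assignment exists. Assign the $k$-th item of the truncated list to level $\lceil F_{k-1}/\eta\rceil\le M$. By monotonicity, its credit is at least $d_k-\eta/n$. If it is the first item on its level $j$, then $F_0'$ plus the credit on lower levels is at least $F_{k-1}+2\eta-\eta\ge j\eta$. This gives condition 1, and condition 2 follows in the same way.

A dynamic program over the items finds an assignment. Its state records which levels are occupied and the total credit on each level, capped at 1. There are at most $(nM+2)^{M+1}$ states, which is polynomial for fixed $M$.

Among all successful guesses, output the order for which $T$ times (4) is largest. By Lemma 5, its expected value is at least
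$$\frac49\cdot\frac{1-26\eta}{1+\eta}\,\mathrm{ADAPT}.$$
A suitable $M=O(1/\varepsilon)$ completes the proof of Theorem 1. ∎

## References

[1] B. C. Dean, M. X. Goemans and J. Vondrák. Approximating the stochastic knapsack problem: the benefit of adaptivity. *Mathematics of Operations Research* 33(4):945–964, 2008. Preliminary version in FOCS 2004.

[2] Z. Barak and I. Talgam-Cohen. Stochastic knapsack: semi-adaptivity gaps and improved approximation. arXiv:2602.24042, 2026.

[3] A. Bhalgat. A (2+ε)-approximation algorithm for the stochastic knapsack problem. Manuscript, 2011.

[4] W. Ma. Improvements and generalizations of stochastic knapsack and multi-armed bandit approximation algorithms. SODA 2014.

[5] W. Ma, D. Simchi-Levi and J. Zhao. Dynamic pricing (and assortment) under a static calendar. *Management Science* 67(4), 2021. arXiv:1811.01077.

[6] E. Samuel-Cahn. Comparison of threshold stop rules and maximum for independent nonnegative random variables. *Annals of Probability* 12(4), 1984.

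[7] R. Kleinberg and S. M. Weinberg. Matroid prophet inequalities. STOC 2012.

[8] D. Blado, W. Hu and A. Toriello. Semi-infinite relaxations for the dynamic knapsack problem with stochastic item sizes. *SIAM Journal on Optimization* 26(3), 2016.

[9] Z. Barak, A. Berlin, I. R. Cohen, A. Eden, O. Porat and I. Talgam-Cohen. Pandora's knapsack via simple policies. arXiv:2509.05956, 2025.
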